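\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{\mathbb S}
\newcommand{\CP}{\mathbb CP^2}
\newcommand{\CPb}{\overline{\mathbb CP}{}^2}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A Kummer construction for almost Ricci-flat spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq4$ the sphere $\sph^n$ carries metrics of diameter one with arbitrarily small Ricci tensor. In dimension four, they are obtained by gluing a Kerr instanton into a collapsed flat manifold. We also construct such metrics on all connected sums of copies of $\CP$ and $\CPb$ with $|\tau|\leq\frac35\chi$. The inequality $|\tau|\leq\frac23\chi$ is necessary.
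\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine which spheres are almost Ricci-flat. A closed connected manifold is called \emph{almost Ricci-flat} if, for every $\delta>0$, it has a Riemannian metric $g$ such that
$$
\diam(g)^2\,\sup|\ric(g)|\leq\delta .
$$
Equivalently, it can be shrunk to a point with Ricci curvature bounded on both sides. If the full curvature tensor is used in this definition, Gromov's theorem \cite{Gro} says that the manifold is finitely covered by a nilmanifold. Since the Ricci tensor determines the curvature in dimensions two and three, $\sph^2$ and $\sph^3$ are not almost Ricci-flat. For $n\geq4$, it is a classical open question whether $\sph^n$ has a Ricci-flat metric (see \cite{Bes} for background). As far as we know, even the weaker question of whether $\sph^n$ is almost Ricci-flat was open for every $n\geq4$.

Apart from Ricci-flat manifolds, almost flat manifolds and torus bundles over them, few examples are available. The closest earlier work is that of M.~Anderson \cite{And}. He starts from the product of a Ricci-flat manifold $B$, such as a torus, with a short circle, and performs a surgery on this circle by means of the Riemannian Schwarzschild metric. The result has the fundamental group of $B$, which is infinite when the total dimension is four. Brendle and Kapouleas \cite{BK} studied a simply connected example with $b_2=22$, where $\mathbb T^4/\pm$ is desingularized by Eguchi-Hanson metrics of both orientations. Structure theorems for almost Ricci-flat four-manifolds are proved in \cite{KL,Lot}. Collapsing Einstein four-manifolds are constructed for instance in \cite{Fos}, on the $K3$ surface, and recently in \cite{Ozu}. In the latter family the topology varies and $\diam^2|\ric|$ does not tend to zero.

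Our method comes from the Kummer construction of Biquard and Minerbe \cite{BM}. They take a quotient of a flat space, or of an explicit gravitational instanton, and replace a neighbourhood of each fixed point by a small copy of a Ricci-flat space with matching asymptotics. We apply this to a flat three-manifold with an isometry of order three. The fixed points of this isometry give short closed geodesics in a thin mapping torus, and the Ricci-flat space that matches a neighbourhood of such a geodesic is a Riemannian Kerr metric. Unlike a circle factor, this geodesic is not central in the fundamental group. For a suitable flat manifold it normally generates the whole group, and a single Kerr instanton produces the four-sphere.

\begin{main}\label{A}
Let $n\geq4$. For every integer $k\geq0$ and every $\delta>0$, the standard sphere $\sph^n$ has a metric $g$ with
$$
\diam(g)\leq1\qquad\text{and}\qquad|\nabla^j\ric(g)|\leq\delta\quad\text{for }0\leq j\leq k .
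$$
Thus $\sph^n$, $n\geq2$, is almost Ricci-flat if and only if $n\geq4$.
\end{main}

We do not obtain Ricci-flat metrics, as there is no counterpart here to the Monge-Amp\`ere deformation of \cite{BM}. The theorem does show that Ricci-flat metrics on spheres cannot be excluded by any obstruction that persists when the Ricci tensor is small at the scale of the diameter.

Other four-manifolds appear when we glue several instantons. We use in particular quotients of Kerr metrics, desingularized by ALE spaces as the quotients of the Taub-NUT metric are in \cite{BM}.

\begin{main}\label{B}
The connected sum $p\,\CP\,\#\,q\,\CPb$ is almost Ricci-flat whenever $q\leq4p+3$ and $p\leq4q+3$. So is the connected sum of any number of copies of $\sph^2\times\sph^2$.
\end{main}

In terms of the Euler characteristic $\chi$ and the signature $\tau$, the condition reads $|\tau|\leq\frac35\chi$. Almost Ricci-flat four-manifolds satisfy the Hitchin-Thorpe inequality $|\tau|\leq\frac23\chi$, and we leave the range in between open. We also treat all products $\sph^p\times\sph^q$ with $p,q\geq2$, and all simply connected five-manifolds with torsion-free homology.

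Section \ref{sec:four} gives the construction in full for $\sph^4$. Section \ref{sec:high} deduces the higher dimensions by iterating Anderson's surgery. Theorem \ref{B} is proved in section \ref{sec:other}, and the remaining examples are collected in section \ref{sec:more}. The appendix contains a local lemma, which is not needed for Theorem \ref{A}.

\section{The four-sphere}\label{sec:four}

We first describe the two pieces, a flat four-manifold and a Kerr instanton. We then glue them and identify the resulting manifold.

\subsection{The flat manifold}

Consider the following isometries of $\R^3$:
\begin{align*}
\sigma_1(x)&=(x_1+\tfrac12,\ \tfrac12-x_2,\ -x_3), &
\sigma_2(x)&=(-x_1,\ x_2+\tfrac12,\ \tfrac12-x_3),\\
\sigma_3(x)&=(\tfrac12-x_1,\ -x_2,\ x_3+\tfrac12), &
c(x)&=(x_3,x_1,x_2).
\end{align*}
The square $\sigma_i^2$ is the translation by the $i$th basis vector $e_i$. With indices modulo $3$, we have
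\begin{equation}\label{relations}
\sigma_1\sigma_2\sigma_3=1,\qquad
\sigma_1\sigma_2^2\sigma_1^{-1}=\sigma_2^{-2},\qquad
c\,\sigma_i\,c^{-1}=\sigma_{i+1}.
\end{equation}
The group $H$ generated by the $\sigma_i$ is the union of the lattice $\Z^3$ and the three cosets $\Z^3\sigma_i$. It acts freely, since an element of $\Z^3\sigma_i$ shifts the coordinate $x_i$ by a number in $\frac12+\Z$. The quotient $W=\R^3/H$ is the Hantzsche-Wendt manifold. The rotation $c$ normalizes $H$, so it induces an isometry of order three of $W$. For $\epsilon>0$, let
$$
X_\epsilon=(W\times\R)\big/\,(w,t)\sim(cw,t+\epsilon).
$$
This is a closed oriented flat four-manifold, whose underlying smooth manifold we call $X$. Each fixed point $w$ of $c$ gives a closed geodesic $\gamma_w$ of length $\epsilon$, the image of $\{w\}\times\R$.

\begin{lem}\label{flat}
The fixed set of $c$ in $W$ is a single circle $C$. For $w\in C$, the class of $\gamma_w$ normally generates $\pi_1(X)$.
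\end{lem}

\begin{proof}
Suppose $x\in\R^3$ projects to a fixed point, so that $hc(x)=x$ for some $h\in H$. The linear parts of the elements of $H$ form the group $V$ of diagonal matrices in $SO(3)$, and the four elements of the coset $Vc$ are conjugate under $V$. After moving $x$ in its $H$-orbit, we may therefore assume that $h$ is the translation by some $v\in\Z^3$. The coordinates of $v=x-c(x)$ add up to zero, so $v=u-c(u)$ for some $u\in\Z^3$. Then $x-u$ is fixed by $c$. The fixed set in $W$ is thus the image of the line $x_1=x_2=x_3$. It is a connected closed one-dimensional submanifold, hence a circle.

It follows that the loops $\gamma_w$ are all freely homotopic. The group $\pi_1(X)$ is generated by $H$ and the screw motion $T(x,t)=(c(x),t+\epsilon)$, which represents them. In the quotient by the normal closure of $T$, the last relation in \eqref{relations} shows that the three $\sigma_i$ have the same image $\sigma$. The first two relations give $\sigma^3=\sigma^4=1$, so the quotient is trivial.
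\end{proof}

\subsection{The Kerr instantons}\label{sec:kerr}

For $R\in O(n-1)$ and $\ell>0$, we set
$$
E(R,\ell)=(\R^{n-1}\times\R)\big/\,(x,t)\sim(Rx,t+\ell),
$$
with the flat metric $g_0=|dx|^2+dt^2$. An \emph{AF space with holonomy $R$ and period $\ell$} will be a complete connected Ricci-flat manifold $(Z,g_Z)$ in which the complement of a compact set is identified with a region $\{|x|>r_0\}$ of $E(R,\ell)$, in such a way that
\begin{equation}\label{AF}
|\nabla^j(g_Z-g_0)|=O(|x|^{-1-j})\qquad\text{for all }j\geq0 .
\end{equation}
In section \ref{sec:other} we will also allow finitely many orbifold points. For $n=4$, we write $R_\alpha$ for the rotation of angle $\alpha$ about the $x_3$-axis.

Let $a\in(-1,1)$ and $m=\sqrt{1-a^2}$. The Riemannian Kerr metric is
\begin{multline*}
g_a=\Sigma\Big(\frac{dr^2}{\Delta}+d\theta^2\Big)
+\frac{\Delta}{\Sigma}\big(dt+a\sin^2\theta\,d\phi\big)^2\\
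+\frac{\sin^2\theta}{\Sigma}\big((r^2-a^2)\,d\phi-a\,dt\big)^2,
\end{multline*}
where $\Delta=r^2-2mr-a^2$, $\Sigma=r^2-a^2\cos^2\theta$, $r\geq1+m$ and $0\leq\theta\leq\pi$. Put
\begin{equation}\label{angles}
\ell=4\pi m(1+m),\qquad\psi=\frac{2\pi t}{\ell},\qquad\tilde\phi=\phi-a\psi .
\end{equation}
It is classical \cite{GH2} that, when $\psi$ and $\tilde\phi$ are both taken modulo $2\pi$, this defines a smooth complete Ricci-flat metric on $Z_a=\R^2\times\sph^2$. Here $(\sqrt{r-1-m},\psi)$ are polar coordinates on $\R^2$ and $(\theta,\tilde\phi)$ are spherical coordinates on $\sph^2$.

To see the asymptotics, define $x\in\R^3$ by
$$
x_1+ix_2=\sqrt{r^2-a^2}\,\sin\theta\,e^{i\phi},\qquad x_3=r\cos\theta .
$$
Increasing $\psi$ by $2\pi$ with $\tilde\phi$ fixed sends $(x,t)$ to $(R_{2\pi a}x,t+\ell)$. The formula for $g_a$, with $\Delta$ replaced by $r^2-a^2$, is the flat metric $g_0$. Therefore
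$$
g_a-g_0=\frac{2mr\,\Sigma}{\Delta\,(r^2-a^2)}\,dr^2
-\frac{2mr}{\Sigma}\Big(dt+a\,\frac{x_1dx_2-x_2dx_1}{r^2-a^2}\Big)^2 .
$$
Since $2r=|x-ae_3|+|x+ae_3|$ and $\Sigma=|x-ae_3|\,|x+ae_3|$, the estimates \eqref{AF} hold. So $Z_a$ is an AF space with holonomy $R_{2\pi a}$. The holonomy $R_{2\pi/3}$ occurs for $a=\frac13$ and for $a=-\frac23$.

\subsection{The glued metric}\label{sec:glue}

We carry out the gluing in the generality needed later. Let $(B,g_B)$ be a closed connected Riemannian manifold of dimension $n-1\geq3$, with an isometry $c$. Its mapping torus $(B\times\R)/(b,t)\sim(cb,t+\epsilon)$ carries the metric $g_B+dt^2$. Let $b_1,\dots,b_l$ be distinct fixed points of $c$ near which $g_B$ is flat. Fix $\rho>0$, independent of $\epsilon$, so small that the balls of radius $3\rho$ about the $b_i$ are disjoint and Euclidean, and that
$$
(2\pi l+7)\rho\leq\diam(g_B).
$$
In Euclidean coordinates centred at $b_i$, the map $c$ is an orthogonal transformation $A_i$. The part of the mapping torus over the $i$th ball is then the tube $\{|x|<3\rho\}$ in $E(A_i,\epsilon)$.

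Suppose that $Z_i$ is an AF space with holonomy $A_i$ and period $\ell_i$, and let $\lambda_i=\epsilon/\ell_i$. After a dilation by $\lambda_i$, the end of $Z_i$ is the region $\{|x|>\lambda_ir_0\}$ of $E(A_i,\epsilon)$, and \eqref{AF} becomes
\begin{equation}\label{scaled}
|\nabla^j(\lambda_i^2g_{Z_i}-g_0)|\leq C_j\,\epsilon\,|x|^{-1-j}.
\end{equation}
Here and below, the constants $C_j$ do not depend on $\epsilon$. For each $i$, we remove the tube $\{|x|<2\rho\}$ and insert the compact domain of $Z_i$ bounded by $\{|x|=2\rho\}$. This gives a closed manifold $M$, whose diffeomorphism type is the same for all small $\epsilon$.

Choose a smooth function $\beta$ of $|x|$, with values in $[0,1]$, equal to $1$ for $|x|\leq\rho$ and to $0$ for $|x|\geq2\rho$. Extend it by $1$ over the core of $Z_i$. We define a metric on $M$ by
$$
g_\epsilon=\beta\,\lambda_i^2g_{Z_i}+(1-\beta)\,g_0
$$
on the inserted pieces, and $g_\epsilon=g_B+dt^2$ elsewhere. It is flat on the shells $\{2\rho<|x|<3\rho\}$.

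\begin{lem}\label{glue}
For small $\epsilon$, we have $\diam(g_\epsilon)\leq2\diam(g_B)$ and, for every $j\geq0$,
$$
\sup_M|\nabla^j\ric(g_\epsilon)|\leq\sup_B|\nabla^j\ric(g_B)|+C_j\,\epsilon .
$$
\end{lem}

\begin{proof}
Outside the inserted pieces, $g_\epsilon$ is locally the product of $g_B$ with a line. Inside them, it is Ricci-flat except on the shells $\{\rho\leq|x|\leq2\rho\}$. Lift such a shell to $\R^{n-1}\times\R$. Since $\rho$ and $\beta$ are fixed, \eqref{scaled} shows that the coefficients of $g_\epsilon-g_0$ and each of their derivatives are $O(\epsilon)$. This proves the estimate on the Ricci tensor.

The rescaled core of $Z_i$ has diameter $O(\epsilon)$. By \eqref{scaled}, a radial segment from the core to $\{|x|=2\rho\}$ has length at most $2\rho+O(\epsilon|\log\epsilon|)$. So every point of $M$ is within distance $3\rho$ of the unmodified region. Take two points $(b,t)$ and $(b',t')$ of that region, with $t,t'\in[0,\epsilon]$. Join $b$ to $b'$ by a minimizing geodesic of $B$. Whenever it crosses one of the balls of radius $2\rho$, go around along the boundary sphere, which adds at most $2\pi\rho$ for each ball. Follow this path at height $t$, then move from $t$ to $t'$. We obtain
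$$
\diam(g_\epsilon)\leq\diam(g_B)+2\pi l\rho+6\rho+\epsilon\leq2\diam(g_B).
$$
\end{proof}

\subsection{The underlying manifold}

We now take $B=W$ and a single point $w\in C$. In suitable Euclidean coordinates at $w$, the isometry $c$ is $R_{2\pi/3}$, so we can insert the Kerr instanton $Z_{1/3}$. Topologically, this is a surgery: a neighbourhood $\sph^1\times D^3$ of $\gamma_w$ is replaced by $D^2\times\sph^2$.

\begin{lem}\label{sphere}
The resulting manifold $M$ is diffeomorphic to $\sph^4$.
\end{lem}

\begin{proof}
By van Kampen's theorem and Lemma \ref{flat}, $M$ is simply connected.

The translations in $t$ define an action of the circle $\R/3\epsilon\Z$ on $X_\epsilon$. It is free except on the torus swept out by $C$, where the stabilizer is $\Z_3$. It extends to the Kerr piece: by \eqref{angles}, with the circle parametrized by $s\in\R/2\pi\Z$, it acts there by
\begin{equation}\label{action}
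(\psi,\tilde\phi)\longmapsto(\psi+3s,\ \tilde\phi-s).
\end{equation}
This is free except on the two discs $D^2\times\{\text{poles}\}$, which form the fixed set of $\Z_3$. So the action on $M$ is free outside the smooth surface $S$ fixed by $\Z_3$. This surface is obtained from the torus by removing an annulus around $\gamma_w$ and attaching the two discs. Hence $S$ is a two-sphere.

Let $N$ be a closed invariant tubular neighbourhood of $S$, and let $P$ be the closure of $M\setminus N$. Then $P$ is a principal circle bundle over a compact three-manifold $Q$ with connected nonempty boundary. The group $\pi_1(Q)$ is the quotient of $\pi_1(P)$ by the class of an orbit. The group $\pi_1(M)$ is the quotient of $\pi_1(P)$ by the normal closure of a meridian of $S$. Now \eqref{action} shows that the orbit of a point of $\{0\}\times\sph^2$ close to a pole is a meridian of $S$. Therefore $\pi_1(Q)=\pi_1(M)=1$.

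It follows that $\partial Q$ is a sphere, and $Q$ is a ball by Perelman's theorem \cite{MT}. Thus $P\cong\sph^1\times D^3$. The disc bundle $N$ has boundary $\sph^1\times\sph^2$, so it is trivial. Finally, every diffeomorphism of $\sph^1\times\sph^2$ extends to $\sph^1\times D^3$ \cite{LP}. Hence $M=P\cup N$ is diffeomorphic to $(\sph^1\times D^3)\cup(D^2\times\sph^2)$ with the standard gluing, which is $\sph^4$.
\end{proof}

Since $W$ is flat, Lemmas \ref{glue} and \ref{sphere} give the following statement.

\begin{thm}\label{S4}
For small $\epsilon>0$, there are metrics $g_\epsilon$ on $\sph^4$, each flat on some open set, such that $\diam(g_\epsilon)\leq2\diam(W)$ and $|\nabla^j\ric(g_\epsilon)|\leq C_j\,\epsilon$ for every $j\geq0$.
\end{thm}

\begin{rem*}
The topology behind Lemma \ref{sphere} is known in knot theory. The orbifold $W/\langle c\rangle$ is the three-sphere with cone angle $2\pi/3$ along the figure-eight knot, and $X$ is the result of surgery on Zeeman's $3$-twist spin of this knot \cite{Zee}; see \cite[Chapter 16]{Hil}. Recognizing $\sph^4$ from a circle action goes back to Fintushel and Pao \cite{Fin,Pao}. What we add is that the Kerr metric reverses this surgery at almost no cost in Ricci curvature.
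\end{rem*}

\section{Spheres of higher dimension}\label{sec:high}

For $n\geq4$, the Riemannian Schwarzschild metric
$$
(1-r^{3-n})\,dt^2+\frac{dr^2}{1-r^{3-n}}+r^2g_{\sph^{n-2}},
\qquad r\geq1,\quad t\in\R\big/\tfrac{4\pi}{n-3}\Z,
$$
is smooth, complete and Ricci-flat on $\R^2\times\sph^{n-2}$. It is an AF space with trivial holonomy. Following Anderson \cite{And}, we use it in the construction of section \ref{sec:glue} with $c$ the identity. If $B_l$ denotes $B$ with $l$ open balls removed, the glued manifold is
\begin{equation}\label{spin}
(B_l\times\sph^1)\cup(\partial B_l\times D^2)=\partial(B_l\times D^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
We prove by induction on $n$ that the required metrics exist and can be chosen flat on some open set. For $n=4$, this is Theorem \ref{S4} after a rescaling independent of $\epsilon$.

Let $n\geq5$, and fix $k$ and $\delta$. Put $\delta'=2^{-k-3}\delta$. By induction, $B=\sph^{n-1}$ has a metric of diameter at most $1$, flat near some point $b_1$, with $|\nabla^j\ric|\leq\delta'$ for $j\leq k$. Keeping this metric fixed, insert one Schwarzschild space at $b_1$. Since $B_1$ is a disc, the manifold \eqref{spin} is $\partial(D^{n-1}\times D^2)=\sph^n$. By Lemma \ref{glue}, for small enough $\epsilon$ the metric $g_\epsilon$ has diameter at most $2$ and satisfies $|\nabla^j\ric|\leq2\delta'$ for $j\leq k$. It is flat on an open set, and $\frac14g_\epsilon$ is the required metric.
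\end{proof}

The same surgery can be performed on any almost Ricci-flat manifold. Indeed, Lemma \ref{flatten} makes the metric flat near finitely many given points, after which Lemma \ref{glue} applies. This proves:

\begin{prop}\label{spinning}
If $B$ is almost Ricci-flat and $\dim B\geq3$, then $\partial(B_l\times D^2)$ is almost Ricci-flat for every $l\geq1$.
\end{prop}

\section{Other four-manifolds}\label{sec:other}

We return to $X_\epsilon$. The circle $C$ has room for any number of instantons with holonomy $R_{2\pi/3}$, and we now look for some that carry signature. To identify the manifolds obtained, we use the following theorem of Fintushel \cite{Fin}, stated here in the form it takes after the solution of the Poincar\'e conjecture.

\begin{quote}
(F) A closed simply connected four-manifold with a nontrivial smooth circle action is diffeomorphic to a connected sum of copies of $\sph^4$, $\CP$, $\CPb$ and $\sph^2\times\sph^2$.
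\end{quote}

\subsection{More instantons}\label{sec:blocks}

A large domain in a four-dimensional AF space has the same boundary as a tube $\{|x|\leq r\}$ in the flat model. We call their union the \emph{closure} of the space. The closure of $Z_a$ is $\partial(D^2\times D^3)=\sph^4$, on which the translations in $\psi$ and $\tilde\phi$ act linearly. Note that $x_3\mapsto-x_3$ is an isometry of $E(R_{2\pi/3},\ell)$, so an AF space can be inserted in $X_\epsilon$ with either orientation.

The instantons of Chen and Teo \cite{CT} are AF spaces with closure $\CP$, and they realize the holonomy $R_\alpha$ for every $\alpha\in(0,2\pi)$; see \cite{BG}, and also \cite{LS}. We will use the one with $\alpha=2\pi/3$, oriented so that its closure is $\CPb$.

Two more spaces arise as quotients of Kerr metrics. For $k=2$ or $4$, take $a=\frac k3-1$ and let $\Z_k$ act isometrically on $Z_a$ by
$$
(\psi,\tilde\phi)\longmapsto\Big(\psi+\frac{2\pi}k,\ \tilde\phi+\frac{2\pi}k\Big).
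$$
By \eqref{angles}, the generator increases $t$ by $\ell/k$ and $\phi$ by $2\pi(1+a)/k=2\pi/3$. So $Z_a/\Z_k$ is an AF orbifold with holonomy $R_{2\pi/3}$ and period $\ell/k$. It has two singular points, the poles of $\{0\}\times\sph^2$. In positively oriented complex coordinates on the two tangent spaces, the generator acts by
$$
\diag(\omega,\omega)\quad\text{and}\quad\diag(\omega,\omega^{-1}),\qquad\omega=e^{2\pi i/k}.
$$

These singularities are the asymptotic cones of the following Ricci-flat ALE manifolds. In both cases, the metric differs from the flat one by $O(|z|^{-4})$, with the corresponding decay of derivatives.
\begin{itemize}
\item The minimal resolution $Y_k$ of $\C^2/\langle\diag(\omega,\omega^{-1})\rangle$, with a Gibbons-Hawking metric whose centres are collinear \cite{GH1}. It is simply connected, its intersection form is negative definite of rank $k-1$, and the action of the diagonal torus extends to it. The space $Y_2$ is the Eguchi-Hanson space.
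\item The quotient $Y'=T^*\R P^2$ of the Eguchi-Hanson space by a free isometric involution \cite{Suv}. It is asymptotic to $\C^2/\langle\diag(i,i)\rangle$, and the action of $SU(2)$ extends to it. It has the rational homology of a point, and its fundamental group is generated by a loop at infinity.
\end{itemize}
For $k=2$, we replace both singular points by $Y_2$. For $k=4$, we replace the first one by $Y'$ and the second one by $Y_4$.

\begin{lem}\label{closure}
After these replacements, the closure of $Z_a/\Z_k$ is diffeomorphic to $2\,\CPb$ for $k=2$ and to $3\,\CPb$ for $k=4$.
\end{lem}

\begin{proof}
The closure of the orbifold is $\sph^4/\Z_k$, the suspension of a lens space. Its desingularization is the union of the two ALE pieces along this lens space. By van Kampen's theorem it is simply connected. Since the lens space is a rational homology sphere, the intersection form is negative definite, of rank $1+1$ for $k=2$ and $0+3$ for $k=4$.

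The circle action $(\psi,\tilde\phi)\mapsto(\psi+s,\tilde\phi-s)$ is given by $\diag(e^{is},e^{-is})$ at the first pole and by $\diag(e^{is},e^{is})$ at the second. It therefore extends over both ALE pieces, and (F) gives the result.
\end{proof}

\subsection{Connected sums}

The orbifold points must also be removed metrically. The Kerr metric is not flat at these points, and a direct patching with an ALE metric would create Ricci curvature as large as the curvature there, which is of order $\epsilon^{-2}$. Biquard and Minerbe meet the same difficulty with the Taub-NUT metric, and they extend the offending term over the ALE space. We only need a small Ricci tensor, so we can erase this term on the orbifold side instead. In particular, the obstruction to Einstein desingularization found in \cite{Biq} plays no role.

\begin{lem}\label{desing}
Let $(M_0,g)$ be a compact Riemannian four-orbifold with isolated singularities, each modelled on the asymptotic cone of one of the ALE spaces above. Let $M$ be the corresponding desingularization. For every $\delta>0$, there is a metric $g'$ on $M$ with
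$$
\sup|\ric(g')|\leq\sup|\ric(g)|+\delta,\qquad\diam(g')\leq\diam(g)+\delta .
$$
\end{lem}

\begin{proof}
By Lemma \ref{flatten}, we may assume that $g$ is flat on a ball of radius $3\rho'$ about each singular point, with $\rho'$ as small as we wish. Rescale the ALE metric by $\eta^2$, and patch it to the flat metric with a fixed cut-off function on the annulus $\{\rho'\leq|z|\leq2\rho'\}$. On this annulus, the two metrics differ by $O(\eta^4)$ in $C^2$, so the Ricci curvature is $O(\eta^4)$. It vanishes further inside. For small $\eta$, the inserted piece has diameter at most $5\rho'$. It remains to choose first $\rho'$ and then $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose distinct points $w_0,\dots,w_p$ on $C$. Inserting $Z_{1/3}$ or $Z_{-2/3}$ at $w_i$ performs a surgery on $\gamma_{w_i}$. By \eqref{angles}, the two identifications of the boundary of the tube with $\sph^1\times\sph^2$ differ by $(\psi,\tilde\phi)\mapsto(\psi,\tilde\phi+\psi)$, that is, by the generator of $\pi_1(SO(3))$. So the two Kerr metrics realize the two possible framings. By Lemma \ref{glue}, every manifold obtained from $X$ by surgeries on the $\gamma_{w_i}$ is almost Ricci-flat.

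Inserting $Z_{1/3}$ at $w_0$ gives $\sph^4$. Recall that the two surgeries on a circle in a simply connected four-manifold produce its connected sums with $\sph^2\times\sph^2$ and with $\CP\#\CPb$ \cite[\S5.2]{GS}. Choosing the framings at $w_1,\dots,w_p$ one after the other, we obtain both $p\,(\sph^2\times\sph^2)$ and $p\,\CP\#p\,\CPb$.

Up to orientation, it remains to treat $p<q\leq4p+3$. We can then write
$$
q-p=j_0+\dots+j_p,\qquad j_i\in\{0,1,2,3\}.
$$
According as $j_i=0$, $1$, $2$ or $3$, insert at $w_i$ the Kerr space $Z_{1/3}$, the Chen-Teo space, the orbifold $Z_{-1/3}/\Z_2$ or the orbifold $Z_{1/3}/\Z_4$. The proof of Lemma \ref{glue} is unaffected by the orbifold points, and gives metrics with bounded diameter and $|\ric|=O(\epsilon)$. For each fixed $\epsilon$, we then apply Lemma \ref{desing} with $\delta=\epsilon$. The resulting smooth manifold $M$ is almost Ricci-flat.

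Let us identify $M$. By Lemma \ref{closure} and the beginning of section \ref{sec:blocks}, the piece inserted at $w_i$ is the complement of a tubular neighbourhood of a circle in $j_i\,\CPb$, where $0\,\CPb=\sph^4$. In a simply connected four-manifold, any circle is isotopic to a standard one inside a ball. So this piece is $(D^2\times\sph^2)\,\#\,j_i\,\CPb$, and
$$
M\cong M'\,\#\,(q-p)\,\CPb,
$$
where $M'$ is obtained from $X$ by surgeries on $\gamma_{w_0},\dots,\gamma_{w_p}$ with some framings. The manifold $M'$ is simply connected by Lemma \ref{flat}. Since $X$ is flat, $\chi(M')=2p+2$ and $\tau(M')=0$. Whatever the framings, these surgeries are realized by Kerr pieces, over which the translations in $t$ extend. So $M'$ has a circle action, and by (F) it is a connected sum of copies of $\CP$, $\CPb$ and $\sph^2\times\sph^2$ with $b_+=b_-=p$. Since $q>p$ and $(\sph^2\times\sph^2)\#\CPb\cong\CP\#2\,\CPb$, we conclude that $M\cong p\,\CP\#q\,\CPb$.
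\end{proof}

\subsection{A constraint on the Euler characteristic}

Some restriction on $(p,q)$ is needed. For any metric on a closed oriented four-manifold, the Gauss-Bonnet and signature formulas give
$$
2\chi\pm3\tau=\frac1{4\pi^2}\int_M\Big(2|W_\pm|^2+\frac{\mathrm{Scal}^2}{24}-\frac{|\ric_0|^2}2\Big),
$$
where $\ric_0$ is the trace-free Ricci tensor and $W_\pm$ are the two halves of the Weyl tensor. If the diameter is $1$ and $|\ric|\leq\delta\leq1$, the volume is bounded by Bishop's inequality. The right-hand side is then at least $-C\delta^2$. Letting $\delta$ tend to zero, we recover the Hitchin-Thorpe inequality $2\chi\geq3|\tau|$. Together with Theorem \ref{B}, this gives:

\begin{cor}
Let $p\leq q$. The manifold $p\,\CP\#q\,\CPb$ is almost Ricci-flat if $q\leq4p+3$, and it is not if $q\geq5p+5$.
\end{cor}

For instance, $\CP$, $2\,\CP$ and $3\,\CP$ are almost Ricci-flat, while $5\,\CP$ is not. We do not know the answer for $4\,\CP$.

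\section{Further examples}\label{sec:more}

Products of almost Ricci-flat manifolds are almost Ricci-flat. So is a principal circle bundle $\pi$ over an almost Ricci-flat manifold. Indeed, for a fixed metric $g$ on the base and a fixed connection form $\vartheta$, the metric $\pi^*g+\epsilon^2\vartheta^2$ has Ricci tensor $\pi^*\ric(g)+O(\epsilon)$ and diameter $\diam(g)+O(\epsilon)$ \cite[Chapter 9]{Bes}.

\begin{cor}
The following manifolds are almost Ricci-flat:
\begin{enumerate}
\item the connected sums of copies of $\sph^2\times\sph^{n-2}$, for $n\geq4$;
\item the products $\sph^p\times\sph^q$, for $p,q\geq2$;
\item the closed simply connected five-manifolds with torsion-free homology.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The case $n=4$ is in Theorem \ref{B}. For $n\geq5$, apply Proposition \ref{spinning} to $B=\sph^{n-1}$. The manifold $B_{l+1}\times D^2$ is the boundary connected sum of $l$ copies of $\sph^{n-2}\times D^3$, so its boundary is $l\,(\sph^2\times\sph^{n-2})$.

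(2) Assume $p\leq q$. The case $p\geq4$ follows from Theorem \ref{A}, and the case $p=2$ from (1). Finally, $\sph^3\times\sph^q$ is a circle bundle over $\sph^2\times\sph^q$.

(3) By the Smale-Barden classification \cite{Bar}, such a manifold is determined up to diffeomorphism by the rank $l$ of $H_2$ and by whether it is spin. The spin ones are $\sph^5$ and those of (1). In the non-spin case $l\geq1$, and we apply Proposition \ref{spinning} to $B=\CP$. This performs $l$ surgeries on $\CP\times\sph^1$. The first one kills the fundamental group and leaves $H_2=\Z$ unchanged. Each of the others is on a null-homotopic circle and adds a summand $\Z$. The result contains a neighbourhood of a projective line in $\CP\times\{\mathrm{pt}\}$, so it is not spin.
\end{proof}

\appendix

\section{Flattening a metric near a point}

The following lemma uses a standard logarithmic cut-off. See \cite{BH} for a general form of this argument.

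\begin{lem}\label{flatten}
Let $g$ be a metric on a compact manifold or orbifold, and let $b$ be a point. For every small $s>0$, there is a metric $g_s$ which is flat near $b$, equals $g$ outside the ball of radius $s$ about $b$, and satisfies
$$
|g_s-g|\leq Cs^2,\qquad\sup|\ric(g_s)|\leq\sup|\ric(g)|+\frac C{|\log s|},
$$
with $C$ independent of $s$.
\end{lem}

\begin{proof}
Take normal coordinates $z$ at $b$, in a uniformizing chart if $b$ is singular. Then $g=e+h$, where $e$ is Euclidean and $|\partial^jh|\leq C|z|^{2-j}$ for $j=0,1,2$. Fix a smooth function $f:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
$$
f_s(z)=f\Big(\frac{\log|z|}{\log s}\Big),\qquad g_s=e+f_sh .
$$
This metric is invariant under the local group. It is flat for $|z|\leq s^2$, it equals $g$ for $|z|\geq s$, and $|g_s-g|\leq Cs^2$. Moreover $|\partial^jf_s|\leq C|z|^{-j}/|\log s|$ for $j=1,2$, so
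$$
\partial^2(f_sh)=f_s\,\partial^2h+O(1/|\log s|).
$$
For a small symmetric tensor $u$, we have
$$
\ric(e+u)=L(\partial^2u)+O\big(|u|\,|\partial^2u|+|\partial u|^2\big),
$$
where $L$ is linear with constant coefficients. On $\{|z|\leq s\}$, the last term is $O(s^2)$ both for $u=h$ and for $u=f_sh$. Therefore $\ric(g_s)=f_s\ric(g)+O(1/|\log s|)$, which proves the lemma.
\end{proof}

\end{document}
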